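\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{pro}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[theo]{Definition}
\newtheorem{exa}[theo]{Example}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}
\newcommand{\Pp}{\mathbf P}
\newcommand{\Ee}{\mathbf E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathbb T}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fL}{\mathfrak L}
\newcommand{\fa}{\mathfrak a}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\eps}{\varepsilon}

\title{Return probabilities of arbitrary symmetric random walks on groups of polynomial growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

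\begin{document}
\maketitle

\begin{abstract}
We give matching upper and lower bounds, up to a constant change of time, for the return probability of every symmetric random walk on a group of polynomial volume growth. No moment, regularity or doubling assumption is made. On a torsion free nilpotent group, the answer is a Feynman--Kac integral over a torus and the constants depend only on the nilpotency class. In class two, the integrand has a closed form involving a trace norm. The proof rests on a product formula for central series and an interpolation argument for polynomial paths. For measures with a finite moment of some positive order, we also construct a geometry whose volume growth gives the return probability up to logarithmic factors in the radius.
\end{abstract}

\section{Introduction}

\subsection{Random walks and return probabilities}

Let $\mu$ be a symmetric probability measure on a countable group $G$. The continuous time random walk $(X_t)_{t\ge0}$ driven by $\mu$ starts at the identity $e$ and, at rate one, is multiplied on the right by an independent sample of $\mu$. Its law at time $t$ is
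$$p_t=e^{-t}\sum_{n\ge0}\frac{t^n}{n!}\,\mu^{(n)},$$
where $\mu^{(n)}$ is the $n$-th convolution power. Our subject is the function $t\mapsto p_t(e)$.

We write $f_1\asymp f_2$ when the ratio of the two functions is bounded above and below by positive constants. For non-increasing functions, $f_1\simeq f_2$ means that $C^{-1}f_1(Ct)\le f_2(t)\le Cf_1(t/C)$ for some $C$. The use of continuous time is a convenience. On the groups considered here, $\mu^{(2n)}(e)\simeq p_n(e)$; see \cite{PSC}. If $\mu(e)\ge3/4$, the spectral theorem even gives $p_{2n}(e)\le\mu^{(n)}(e)\le p_n(e)$.

Suppose that $G$ has polynomial volume growth of degree $d$. When $\mu$ has finite generating support, $p_t(e)\simeq t^{-d/2}$ for large $t$ by a theorem of Varopoulos \cite{Var}; see also \cite{HSC}. With long jumps, the answer depends on how the jumps are placed in the group. The following theorem extends earlier work of Saloff-Coste and Zheng \cite{SCZ}.

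\begin{theo}[Chen, Kumagai, Saloff-Coste, Wang and Zheng \cite{CKSWZ}]\label{th-old}
Let $\mu$ be a finite convex combination, with generating support, of symmetric measures $\mu_i$. Assume that each $\mu_i$ is carried by a subgroup $H_i$ with word length $|\cdot|_i$ and growth degree $d_i$, on which $\mu_i(h)\asymp(1+|h|_i)^{-d_i-\alpha_i}$ with $\alpha_i\in(0,2)$. Then $\mu^{(n)}(e)\asymp n^{-\gamma}$, where $\gamma$ is the growth exponent of an explicit quasi-norm on $G$.
\end{theo}

Regularly varying tails are also treated in \cite{CKSWZ}. Limit theorems for such walks are proved in \cite{CKSWZ2}, and further stable-like families are compared in \cite{SCZha}. Local limit theorems under moment assumptions appear in \cite{DH,BB}. For general symmetric measures, Tao \cite{Tao} describes the structure forced by a polynomial lower bound on the return probability, in terms of nilprogressions of bounded rank.

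All these results involve a geometry of bounded dimension, and a general measure has no such geometry. Already on $\Z$, a measure carried by a lacunary sequence imitates walks on $\Z^m$ with $m$ unbounded, and it can do so while having a finite moment of positive order. On an abelian group this causes no trouble, because Fourier inversion gives
\begin{equation}\label{fourier}
p_t(e)=\int_{\widehat G}e^{-t\psi(\xi)}\,d\xi,\qquad \psi(\xi)=\sum_g\mu(g)(1-\re\xi(g)).
\end{equation}
The purpose of this paper is to obtain a substitute for (\ref{fourier}) on every group of polynomial growth, valid for every symmetric measure.

\subsection{Random walks with arbitrary jumps}

Let $G$ be a countable torsion free nilpotent group of class $s$. By Mal'cev's theory \cite[Chapter 6]{Seg}, $G$ is a subgroup of $\exp\fg$, where $\fg$ is a nilpotent Lie algebra over $\Q$, of class $s$, spanned by $\log G$.

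\begin{defin}
Let $\fL\subset\fg$ be the additive group generated by $\log G$. It is invariant under $\Ad G$. Let $\T$ be the compact group of characters of $\fL$, with Haar probability measure $d\xi$. Set
\begin{align*}
\psi(\xi)&=\sum_{g\in G}\mu(g)\big(1-\re\xi(\log g)\big),\\
q(t)&=\int_\T\Ee\Big[\exp\Big(-\int_0^t\psi(\xi\circ\Ad X_u)\,du\Big)\Big]\,d\xi .
\end{align*}
\end{defin}

When $G$ is finitely generated, $\fL$ is a lattice and $\T$ is a torus whose dimension is the Hirsch length of $G$. Our main result is the following.

\begin{theo}\label{th-main}
For each $s$ there is a constant $C=C(s)$ such that, for every countable torsion free nilpotent group of class $s$, every symmetric probability measure on it, and every $t>0$,
$$q(Ct)\le p_t(e)\le 2^s\,q(t/C).$$
\end{theo}

By Gromov's theorem \cite{Gro}, any group of polynomial growth has a torsion free nilpotent subgroup of finite index. Theorem \ref{th-pol} transfers Theorem \ref{th-main} to all these groups.

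For $s=1$, the definition of $q$ is (\ref{fourier}). In general, the integrand is positive, so no cancellation is left, and the walk enters only through its linear action on $\fL$. Given that action, $q(t)$ is the probability that a sum of independent vectors of $\fL$ vanishes. Here is a first consequence.

\begin{cor}\label{cor-ab}
In the setting of Theorem \ref{th-main}, $p_t(e)\le\int_\T e^{-t\psi(\xi)/C}d\xi$ with $C=C(s)$. That is, up to a change of time, the walk on $G$ is no more concentrated than the abelian walk on $\fL$ with steps $\log g$.
\end{cor}

In class two, the expectation can be evaluated. Let $\vartheta_\xi(g,h)\in(-\pi,\pi]$ be the argument of $\xi([\log g,\log h])$. Let $\|\cdot\|_1$ be the trace norm, that is, the sum of the singular values. Set
\begin{equation}\label{omega}
\omega(\xi)=\inf_{E\subset G\text{ finite}}\Big\{\mu(G\setminus E)+\Big\|\Big(\sqrt{\mu(g)\mu(h)}\;\vartheta_\xi(g,h)\Big)_{g,h\in E}\Big\|_1\Big\}.
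\end{equation}

\begin{theo}\label{th-two}
There is an absolute constant $C$ such that, if $s=2$, then for every symmetric $\mu$ and every $t>0$,
$$\int_\T e^{-Ct(\psi(\xi)+\omega(\xi))}\,d\xi\le p_t(e)\le\int_\T e^{-t(\psi(\xi)+\omega(\xi))/C}\,d\xi.$$
\end{theo}

On the Heisenberg group, this recovers exponents from Theorem \ref{th-old}. It also gives sharp answers far outside the range of that theorem; see Section \ref{sec-exa}. In class three and higher, we do not obtain a closed formula like (\ref{omega}). However, for all classes and all measures with a finite moment of positive order, Theorem \ref{th-geom} computes the exponents of $p_t(e)$ from an explicit metric on $G$. The H\"older estimates of \cite{CKSWZ} are not addressed here.

Several ideas in the proofs have classical sources. Decomposing along the center to obtain magnetic operators is familiar from the Heisenberg group \cite{BVZ}. Lemma \ref{lem-up} is a form of the diamagnetic inequality \cite{DM}, and Lemma \ref{lem-low} is related to the Berezin--Lieb inequalities \cite{Lieb}. Replacing a magnetic field by a positive potential is in the spirit of the uncertainty principles of Fefferman--Phong and Helffer--Nourrigat \cite{Fef,HN}, whose constants depend on the dimension. The function $q$ is a discrete analog of the mean of $\det^{-1/2}$ of the Malliavin covariance matrix. Groups of polynomial paths go back to Hall, Petresco and Lazard; see \cite{Lei}.

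\subsection{Dirichlet forms and states}\label{sec-states}

Let $\Gamma$ be a countable group equipped with a finite symmetric measure $\nu$. Put $L=\sum_g\nu(g)(e-g)$, so that the associated walk has law $p_t=e^{-tL}$. The Dirichlet form is $\cE_\nu(f,f)=\frac12\sum_{x,g}|f(xg)-f(x)|^2\nu(g)$.

A \emph{state} is a function $\phi(g)=\langle\pi(g)v,v\rangle$, where $\pi$ is a unitary representation of $\Gamma$ and $v$ is a unit vector. Its \emph{energy} is
$$\cE(\phi)=\sum_g\nu(g)(1-\phi(g))=\langle\pi(L)v,v\rangle=\tfrac12\sum_g\nu(g)\|\pi(g)v-v\|^2 .$$
We use the following standard facts.

\begin{itemize}
\item[(S1)] Products and complex conjugates of states are states. The function $\ell_\phi=(1-\re\phi)^{1/2}$ is subadditive on $\Gamma$, and $\ell_{\phi\phi'}\le\ell_\phi+\ell_{\phi'}$. Hence $\cE(\phi\phi')^{1/2}\le\cE(\phi)^{1/2}+\cE(\phi')^{1/2}$.
\item[(S2)] By Jensen's inequality, $\sum_gp_t(g)\phi(g)=\langle e^{-t\pi(L)}v,v\rangle\ge e^{-t\cE(\phi)}$.
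\item[(S3)] A state that equals $1$ on a normal subgroup is a state of the quotient. A character of a subgroup, extended by zero, is a state.
\item[(S4)] The states form a compact convex set on which $\cE$ is affine and continuous. Those with prescribed values of modulus one on a given subset form a closed face. If this face is not empty, $\cE$ attains its minimum on it at a pure (extreme) state. A pure state restricts to a character on the center.
\end{itemize}

\subsection{Guide to the reader}

Section \ref{sec-central} shows that $p_t(e)$ factors along any central series, each factor being determined by ground state energies (Theorem \ref{th-prod}). Section \ref{sec-lin} proves a similar factorization for $q(t)$. Section \ref{sec-comp}, which contains the main step, compares the two families of ground state energies. Theorem \ref{th-main} is then deduced and extended to groups of polynomial growth. Section \ref{sec-two} proves Theorem \ref{th-two} and gives examples. Section \ref{sec-geom} concerns measures with a finite moment.

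\section{Central series and ground state energies}\label{sec-central}

\subsection{The product formula}

\begin{defin}\label{def-lambda}
Let $Z$ be a central subgroup of $\Gamma$. For $\zeta\in\widehat Z$ and $t\ge0$, set
$$\lambda(\zeta)=\min\{\cE(\phi):\phi\text{ a state},\ \phi|_Z=\zeta\},\qquad I(t)=\int_{\widehat Z}e^{-t\lambda(\zeta)}\,d\zeta .$$
\end{defin}

The minimum exists by (S3) and (S4), and the sets $\{\lambda\le a\}$ are compact. By (S1), $\sqrt\lambda$ is subadditive, so it defines an invariant pseudo-metric on $\widehat Z$.

Let $G=G_1\supset\dots\supset G_{s+1}=\{e\}$ be a central series. Denote by $\lambda_k$ and $I_k$ the objects of Definition \ref{def-lambda} for the central subgroup $G_k/G_{k+1}$ of $G/G_{k+1}$, with the image of $\mu$.

\begin{theo}\label{th-prod}
For any countable group with a central series of length $s$, any symmetric probability measure, and any $t>0$,
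$$\prod_{k=1}^sI_k(st)\le p_t(e)\le\prod_{k=1}^sI_k(t/s).$$
\end{theo}

\begin{rem}
A finitely generated torsion free nilpotent group has a central series with infinite cyclic factors. Its return probability is thus a product of integrals over circles. For the center of the Heisenberg group and simple random walk, $\lambda$ is the bottom of the spectrum of a normalized Harper operator.
\end{rem}

\subsection{Upper bounds on return probabilities}

The next two lemmas hold in the setting of Definition \ref{def-lambda}, with no assumption on $\Gamma/Z$.

\begin{lem}\label{lem-up}
Let $K$ be a subgroup of $\Gamma$ with $K\cap Z=\{e\}$. Then $p_{t+u}(K)\le I(t)\,p_u(KZ)$ for all $t,u\ge0$.
\end{lem}

\begin{proof}
Define $\chi_\zeta(kz)=\zeta(z)$ on $KZ$ and $\chi_\zeta=0$ elsewhere. This is a state, and $\int\chi_\zeta\,d\zeta=\mathbf 1_K$. Write $\chi_\zeta=\langle\pi(\cdot)v,v\rangle$ with $v$ cyclic. Then $Z$ acts by the scalar $\zeta$, so $\pi(L)\ge\lambda(\zeta)$. By the spectral theorem,
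$$\sum_gp_{t+u}(g)\chi_\zeta(g)\le e^{-t\lambda(\zeta)}\sum_gp_u(g)\chi_\zeta(g)\le e^{-t\lambda(\zeta)}p_u(KZ).$$
Now integrate over $\zeta$.
\end{proof}

\subsection{Lower bounds on return probabilities}

\begin{lem}\label{lem-low}
If $a,b>1$ and $1/a+1/b=1$, then $p_t(e)\ge I(at)\,p_{bt}(Z)$.
\end{lem}

\begin{proof}
Fix $\zeta$ and a state $\langle\pi(\cdot)v,v\rangle$ attaining $\lambda(\zeta)$. Let $\rho$ be the left regular representation of $\Gamma/Z$ and let $\delta$ be the Dirac mass at its identity. The state of $v\otimes\delta$ in $\pi\otimes\rho$ is the function $\chi_\zeta$ of the previous proof, with $K=\{e\}$.

Let $R$ be right convolution by $L$ on $\ell^2(\Gamma/Z)$. It is self-adjoint and commutes with $\rho$, and $R\delta=\rho(L)\delta$. Therefore $R^n\delta=\rho(L)^n\delta$ for all $n$. Fix $\eps>0$, let $\Delta_j=[j\eps,(j+1)\eps)$ for $j\ge0$, and set
$$f_j=\mathbf 1_{\Delta_j}(R)\delta=\mathbf 1_{\Delta_j}(\rho(L))\delta .$$
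The first expression shows that the vectors $v\otimes f_j$ lie in mutually orthogonal subspaces invariant under $\pi\otimes\rho$. The second shows that, when $f_j\neq0$, the state of $f_j/\|f_j\|$ has energy at most $(j+1)\eps$. By (S1), the state of $v\otimes f_j/\|f_j\|$ has energy at most $a\lambda(\zeta)+b(j+1)\eps$. Applying (S2) in each subspace, we get
$$\sum_gp_t(g)\chi_\zeta(g)\ge e^{-at\lambda(\zeta)}\sum_j\|f_j\|^2e^{-bt(j+1)\eps}\ge e^{-at\lambda(\zeta)-bt\eps}\,p_{bt}(Z).$$
Let $\eps\to0$ and integrate over $\zeta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th-prod}]
For $s=1$, this is (\ref{fourier}). For $s\geq 2$, the two lemmas applied to $Z=G_s$ give
$$I_s(st)\,p_{st/(s-1)}(G_s)\le p_t(e)\le I_s(t/s)\,p_{(s-1)t/s}(G_s).$$
Since $p_t(G_s)$ is the return probability on $G/G_s$, the result follows by induction.
\end{proof}

\section{The linearized walk}\label{sec-lin}

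From now on, and until Section \ref{sec-pol}, $G$ is torsion free nilpotent of class $s$. Let $(\fg_k)$ be the lower central series of $\fg$, and set
$$G_k=G\cap\exp\fg_k,\qquad \fL_k=\fL\cap\fg_k,\qquad B_k=\fL_k/\fL_{k+1}.$$
The notation $\lambda_k,I_k$ refers to this central series $(G_k)$.

Consider the group $\fL\rtimes G$ with product $(y,g)(y',g')=(y+\Ad(g)y',gg')$. Equip it with the sum of the images of $\mu$ under $g\mapsto(0,g)$ and $g\mapsto(\log g,e)$. This measure is symmetric. The walk it drives is $(Y_t,X_t)$, where $X$ is the original walk and
$$Y_t=\sum_{\tau_i\le t}\Ad(X_{\tau_i})\log\eta_i .$$
Here $(\tau_i)$ is a Poisson process of rate one, the $\eta_i$ have law $\mu$, and all of these are independent of each other and of $X$. Consequently,
\begin{equation}\label{mX}
m_X(\xi):=\Ee[\xi(Y_t)\mid X]=\exp\Big(-\int_0^t\psi(\xi\circ\Ad X_u)\,du\Big),
\end{equation}
and $q(t)=\Pp(Y_t=0)$.

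\begin{defin}
The group $\Gamma_k=(\fL/\fL_{k+1})\rtimes(G/G_k)$ is a quotient of $\fL\rtimes G$ in which $B_k$ is central. Denote by $\sigma_k(\beta)$, $\beta\in\widehat B_k$, and $J_k(t)$ the objects of Definition \ref{def-lambda} for $B_k\subset\Gamma_k$.
\end{defin}

\begin{rem}\label{rem-schr}
The numbers $\sigma_k$ are related to Schr\"odinger operators with potential $\psi$. Let $\xi$ be a character of $\fL/\fL_{k+1}$ extending $\beta$. The formula $(\pi(y,g)f)(x)=\xi(\Ad(x)y)f(xg)$ defines a representation of $\Gamma_k$ on $\ell^2(G/G_k)$. Hence, for every unit vector $f$,
\begin{equation}\label{schr}
\sigma_k(\beta)\le\cE_\mu(f,f)+\sum_x|f(x)|^2\,\psi(\xi\circ\Ad x).
\end{equation}
In the other direction, let $\psi_k(\beta)$ be the minimum of $\psi$ over these extensions $\xi$. Restricting a state to $\fL/\fL_{k+1}$ and using Bochner's theorem gives
\begin{equation}\label{psik}
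\sigma_k(\beta)\ge\psi_k(\beta).
\end{equation}
\end{rem}

\begin{pro}\label{pro-q}
For all $t>0$,
$$2^{-s}\prod_{k=1}^sJ_k(2st)\le q(t)\le\prod_{k=1}^sJ_k(t/s).$$
\end{pro}

\begin{proof}
Lemma \ref{lem-up}, applied in $\Gamma_k$ with $K=G/G_k$, gives
$$\Pp(Y_{t+u}\in\fL_{k+1})\le J_k(t)\,\Pp(Y_u\in\fL_k).$$
The upper bound follows by iteration.

For the lower bound, choose numbers $a_k$ such that $S_k=\{\sigma_k\le a_k\}$ has positive Haar measure $|S_k|$. Consider the probability measures on $\widehat B_k$ whose Fourier transform extends to a state of $\Gamma_k$ of energy at most $a_k$. They form a closed convex set containing the Dirac masses at the points of $S_k$. This set therefore contains the uniform measure on $S_k$. Let $\phi_k$ be a corresponding state, viewed on $\fL\rtimes G$, and let $\phi=\phi_1\cdots\phi_s$. By (S1), $\cE(\phi)\le s\sum_ka_k$.

The restriction of $\phi_k$ to $\fL$ is the Fourier transform of a probability measure $\nu_k$. This measure is carried by the annihilator $\fL_{k+1}^\perp\subset\T$, and its image in $\widehat B_k=\fL_{k+1}^\perp/\fL_k^\perp$ is uniform on $S_k$. If $h_k$ is the Haar probability measure of $\fL_k^\perp$, it follows that $h_k*\nu_k\le|S_k|^{-1}h_{k+1}$. By induction,
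$$\nu_1*\dots*\nu_s\le w^{-1}\,d\xi,\qquad w=\prod_k|S_k|.$$

Write $\phi=\langle\pi(\cdot)v,v\rangle$. We have just shown that the spectral measure of $v$ for $\pi|_\fL$ has density at most $w^{-1}$. The same holds for $\pi(x)v$, $x\in G$, because $\Ad x$ preserves Haar measure on $\T$. By (\ref{mX}), $\Ee[\pi(Y_t)\mid X]$ is the positive operator $M$ associated with the function $m_X$ by the spectral theorem. By the Cauchy--Schwarz inequality,
$$|\langle M\pi(x)v,v\rangle|\le\langle M\pi(x)v,\pi(x)v\rangle^{1/2}\langle Mv,v\rangle^{1/2}\le w^{-1}\int_\T m_X\,d\xi .$$
Take $x=X_t$, take expectations and use (S2). This gives $e^{-t\cE(\phi)}\le q(t)/w$, whence
$$q(t)\ge\prod_k e^{-sta_k}\,|\{\sigma_k\le a_k\}| .$$
It remains to optimize over the $a_k$, using
$$J_k(2u)=\int_0^\infty2ue^{-2ua}|\{\sigma_k\le a\}|\,da\le2\sup_ae^{-ua}|\{\sigma_k\le a\}|$$
with $u=st$.
\end{proof}

\section{Comparison of ground state energies}\label{sec-comp}

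We now compare $\lambda_k$ with $\sigma_k$. The groups $G\times G$ and $\fL\rtimes G$ are both quotients of a group of polynomial paths: the first records the two endpoints of a path, and the second records its value and derivative at one point. We move states from one quotient to the other by taking products of reparametrized copies. The number of copies depends only on $s$, which is why the dimension never enters.

\subsection{Polynomial paths}

The elements of $\exp(\fg\otimes\Q[u])$ are polynomial paths $x(u)$ in $\exp\fg$, multiplied pointwise. For $g\in G$ and $r\in\Z[u]$, put $g^r=\exp(r\log g)$. Let $\cP_d$ be the group generated by the $g^r$ with $\deg r\le d$. By the Campbell--Hausdorff formula, $\log x$ has degree at most $sd$ for $x\in\cP_d$. For a state $\phi$ on $\cP_d$, use the energy
$$\cE_d(\phi)=\sum_{i=0}^d\sum_g\mu(g)\big(1-\phi(g^{u^i})\big).$$

Evaluation at an integer $n$ is a homomorphism $\cP_d\to G$. Reduction modulo $(u-n)^2$ is a homomorphism
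\begin{equation}\label{jet}
\cP_d\to\fL\rtimes G,\qquad g^r\mapsto\big(r'(n)\log g,\;g^{r(n)}\big).
\end{equation}

Let $\fa$ be one of the two ideals $(u^2)$ and $(u^2-u)$ of $\Q[u]$, and set
$$K_{d,k}=\cP_d\cap\exp(\fg_k\otimes\fa).$$
These subgroups are normal, $K_{d,s+1}$ is trivial, and $K_{d,k}$ is central modulo $K_{d,k+1}$. If $\fa=(u^2)$, then (\ref{jet}) with $n=0$ identifies $\cP_1/K_{1,1}$ with $\fL\rtimes G$. If $\fa=(u^2-u)$, then $x\mapsto(x(0),x(1))$ identifies $\cP_1/K_{1,1}$ with $G\times G$.

\begin{defin}
A \emph{substitution operator} is a map $Tr=\sum_ja_j\,r\circ\gamma_j$ on $\Q[u]$, where the sum is finite, $a_j\in\Z$, $\gamma_j\in\Z[u]$, and $\fa\circ\gamma_j\subset\fa$. For a path $x$, put $\widetilde Tx=\prod_j(x\circ\gamma_j)^{a_j}$, in any fixed order.
\end{defin}

\begin{lem}\label{lem-T}
For every $M\ge1$ there are an integer $N\ge1$ and a substitution operator $T$ such that, whenever $\deg r\le M$,
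\begin{enumerate}
\item[(i)] $Tr=Nr'(0)\,u$, in the case $\fa=(u^2)$;
\item[(ii)] $Tr=N[(1-h)\,r(0)+h\,r(1)]$ with $h=1-(1-u^M)^M$, in the case $\fa=(u^2-u)$.
\end{enumerate}
In case (i), the $\gamma_j$ are linear. In both cases, $Tr=0$ if $r\in\fa$ and $\deg r\le M$.
\end{lem}

\begin{proof}
(i) Take $\gamma_j=ju$ for $0\le j\le M$. Solve the Vandermonde system $\sum_ja_jj^m=N\mathbf 1_{\{m=1\}}$, $0\le m\le M$.

(ii) Consider the rational span of the vectors $(1,w,\dots,w^M)$ with $w\in\fa\cap\Z[u]$. It equals $\Q\oplus\fa\oplus\fa^2\oplus\dots\oplus\fa^M$. Indeed, replacing $w$ by its integer multiples separates the coordinates, and $m$-th powers span $\fa^m$ by polarization. Set
$$c_m=(1-h)(-h)^m+h(1-h)^m .$$
Then $c_0=1$. For $1\le m\le M$, the polynomial $c_m$ is a multiple of $h(1-h)$, which lies in $\fa^M\subset\fa^m$. Hence there are integers $N\geq 1$ and $a_j$, and polynomials $w_j\in\fa\cap\Z[u]$, with $\sum_ja_jw_j^m=Nc_m$ for $0\le m\le M$.

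Put $\gamma_j=h+w_j$. Since $\gamma_j(0)=0$ and $\gamma_j(1)=1$, we have $\fa\circ\gamma_j\subset\fa$. Taylor's formula gives
$$\sum_ja_j\,r(h+w_j)=N\sum_{m=0}^M\frac{r^{(m)}(h)}{m!}\,c_m=N[(1-h)r(0)+hr(1)].\qedhere$$
\end{proof}

The logarithm is additive on $\exp\fg_k$ modulo $\fg_{k+1}$. Therefore the operators of Lemma \ref{lem-T} satisfy
\begin{equation}\label{deeper}
y\in\exp(\fg_k\otimes\fa),\ \ \deg\log y\le M\quad\Longrightarrow\quad\widetilde Ty\in\exp(\fg_{k+1}\otimes\fa).
\end{equation}

Put $Z=G_s$. Fix $\zeta\in\widehat Z$ and an additive map $\ell:\Z[u]\to\Z$. Say that a state $\phi$ on $\cP_d$ has \emph{type} $\ell$ if
$$\phi(z^r)=\zeta(z)^{\ell(r)}\quad\text{for all }z\in Z\text{ and }\deg r\le d.$$

\begin{lem}\label{lem-step}
Let $T$ be given by Lemma \ref{lem-T} with $M=sd$, and let $d'=d\max_j\deg\gamma_j$. Let $\phi$ be a state on $\cP_{d'}$ of type $\ell$ that equals $1$ on $K_{d',k+1}$. Then there is a state $\phi'$ on $\cP_d$ of type $\ell\circ T$ that equals $1$ on $K_{d,k}$ and satisfies
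$$\cE_d(\phi')\le C(s,d)\,\cE_{d'}(\phi).$$
\end{lem}

\begin{proof}
By (S4), we may assume that $\phi$ is pure. Its restriction to $K_{d',k}$ is then a character. The maps $x\mapsto x\circ\gamma_j$ are homomorphisms $\cP_d\to\cP_{d'}$, and they send $K_{d,k}$ into $K_{d',k}$. Define
$$\phi'(x)=\prod_j\phi(x\circ\gamma_j)^{a_j},$$
where $\phi^a$ stands for $\bar\phi^{|a|}$ when $a<0$. This is a state, and its type is $\ell\circ T$. For $x\in K_{d,k}$, we have $\phi'(x)=\phi(\widetilde Tx)$, which equals $1$ by (\ref{deeper}).

Finally, $g^{u^i}\circ\gamma_j$ is a product of elements $g^{\pm u^m}$ with $m\le d'$. The number of factors is bounded in terms of $d$ and $T$ alone. The energy bound now follows from (S1).
\end{proof}

\begin{pro}\label{pro-comp}
There are nonzero integers $N_1,N_2$ and a constant $C$, depending only on $s$, with the following properties.
\begin{enumerate}
\item[(a)] For $\beta\in\widehat B_s$, the character $\beta^\flat(z)=\beta(N_1\log z)$ of $Z$ satisfies $\lambda_s(\beta^\flat)\le C\sigma_s(\beta)$.
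\item[(b)] We have $N_2B_s\subset\log Z$. For $\zeta\in\widehat Z$, the character $\zeta^\sharp(b)=\zeta(\exp N_2b)$ of $B_s$ satisfies $\sigma_s(\zeta^\sharp)\le C\lambda_s(\zeta)$.
\end{enumerate}
\end{pro}

\begin{proof}
For either ideal, put $d_0=1$. For $k=1,\dots,s$, let $T_k$ and $d_k$ be the operator $T$ and the degree $d'$ of Lemma \ref{lem-step} for $d=d_{k-1}$. These data depend only on $s$. Start from a state of type $\ell$ on $\cP_{d_s}$ and apply that lemma for $k=s,s-1,\dots,1$. We obtain a state on $\cP_1/K_{1,1}$ of type $\ell\circ T_s\circ\dots\circ T_1$. The energy has been multiplied by at most $C(s)$.

(a) Take $\fa=(u^2-u)$ and $\zeta=\beta\circ\log$. Pull back a state attaining $\sigma_s(\beta)$ by the homomorphism (\ref{jet}) with $n=2$. The result has type $\ell(r)=r'(2)$ and energy at most $C\sigma_s(\beta)$.

Each $T_k$ multiplies $r(1)-r(0)$ by a positive integer. Moreover, $\ell(T_sr)=Nh'(2)(r(1)-r(0))$, with $N$ and $h$ as in Lemma \ref{lem-T}, and $h'(2)\ne0$. So the final state $\phi$ has type $r\mapsto N_1(r(1)-r(0))$ with $N_1\neq0$. It is a state on $G\times G$, and $g^u$ corresponds to $(e,g)$. Thus $g\mapsto\phi(g^u)$ is a state on $G$ that extends $\beta^\flat$ and has energy at most $C\sigma_s(\beta)$.

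(b) Take $\fa=(u^2)$. Then all $d_k$ equal $1$, and all $T_k$ equal one operator $T$, with $Tr=Nr'(0)u$ for $\deg r\le s$.

We first show that $N^sB_s\subset\log Z$. Given $b\in B_s$, choose $x\in\cP_1$ with image $(b,e)$ in $\fL\rtimes G$. Then $x=\exp(ub)\,y$ with $y\in\exp(\fg\otimes\fa)$. Since $b$ is central, $\widetilde Tx=\exp(Nub)\,\widetilde Ty$, and this path still lies in $\cP_1$. Using (\ref{deeper}) $s$ times, we get $\exp(N^sub)\in\cP_1$. Evaluating at $u=1$ gives $\exp(N^sb)\in G\cap\exp\fg_s=Z$.

Now pull back a state attaining $\lambda_s(\zeta)$ by evaluation at $1$. The result has type $r\mapsto r(1)$ and energy $2\lambda_s(\zeta)$. The final state $\phi$ lives on $\fL\rtimes G$ and has type $r\mapsto N^sr'(0)$. In other words,
$$\phi(0,z)=1,\qquad\phi(\log z,e)=\zeta(z)^{N^s}\qquad(z\in Z).$$
By (S3), $\phi$ is a state on $\Gamma_s$. By (S4), we may take it to be pure, so that it restricts to a character $\beta$ on $B_s$. For $b\in B_s$,
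$$\beta(b)^{N^s}=\beta(N^sb)=\zeta(\exp N^{2s}b).$$
With $N_2=N^{2s}$, the state $\phi^{N^s}$ extends $\zeta^\sharp$. By (S1), its energy is at most $C\lambda_s(\zeta)$.
\end{proof}

\subsection{Application to nilpotent groups}

\begin{theo}\label{th-J}
There is $C=C(s)$ such that, for every symmetric $\mu$ and every $t>0$,
$$\prod_{k=1}^sJ_k(Ct)\le p_t(e)\le\prod_{k=1}^sJ_k(t/C).$$
\end{theo}

\begin{proof}
The maps $\beta\mapsto\beta^\flat$ and $\zeta\mapsto\zeta^\sharp$ are dual to injective homomorphisms. They are therefore surjective homomorphisms of compact groups, and they send Haar measure to Haar measure. Proposition \ref{pro-comp} thus gives $J_s(Ct)\le I_s(t)$ and $I_s(Ct)\le J_s(t)$. Applied to $G/G_{k+1}$, it gives the same inequalities for each $k$. Now use Theorem \ref{th-prod}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th-main}]
Combine Theorem \ref{th-J} with Proposition \ref{pro-q}.
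\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-ab}]
By (\ref{psik}), $J_k(t)\le\int e^{-t\psi_k(\beta)}d\beta$. The $\psi_k$ are the ground state energies of the abelian group $\fL$, for the series $(\fL_k)$ and the image of $\mu$ under $\log$. Theorem \ref{th-prod} for this group gives
$$\prod_k\int e^{-st\psi_k(\beta)}d\beta\le\int_\T e^{-t\psi(\xi)}d\xi .$$
Conclude with Theorem \ref{th-J}.
\end{proof}

\subsection{Application to groups of polynomial volume growth}\label{sec-pol}

Let $G$ be finitely generated of polynomial growth. Let $H$ be a torsion free nilpotent subgroup of finite index $m$, and let $W\ni e$ be a set of representatives of the cosets $Hg$. For $w\in W$ and $g\in G$, write $wg=c(w,g)w'$ with $c(w,g)\in H$ and $w'\in W$. Define a probability measure on $H$ by
$$\nu(x)=\frac1m\sum_{w\in W}\mu\big(\{g:c(w,g)=x\}\big).$$
It is symmetric, because the bijection $(w,g)\mapsto(w',g^{-1})$ inverts $c$.

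\begin{theo}\label{th-pol}
Let $\mu$ be any symmetric probability measure on $G$ with generating support. Let $q$ be the function associated with $(H,\nu)$. Then $p_t(e)\simeq q(t)$. The constants depend only on $G$, $H$, $W$ and a lower bound for $\mu$ on a fixed finite generating set.
\end{theo}

\begin{proof}
For $f\in\ell^2(G)$ and $w\in W$, define $f_w\in\ell^2(H)$ by $f_w(x)=f(xw)$. Then
$$\cE_\mu(f,f)=\frac12\sum_{x,w,g}\mu(g)\,|f_{w'}(x\,c(w,g))-f_w(x)|^2 .$$
Set $D(f)=\sum_{w_1,w_2}\|f_{w_1}-f_{w_2}\|^2$. Writing the elements of $W$ as words in the generators shows that $D(f)\le C\cE_\mu(f,f)$. The triangle inequality then gives
$$\cE_\mu(f,f)\asymp\cE_\nu(f_e,f_e)+D(f)\asymp\sum_w\cE_\nu(f_w,f_w)+D(f).$$
The last form belongs to the operator $L'=L_\nu\otimes1+1\otimes\Delta$, where $\Delta$ is a Laplacian on the finite set $W$.

Both $L_\mu$ and $L'$ commute with left translations by $H$. On such operators, $\operatorname{Tr}A=\sum_w\langle A\delta_w,\delta_w\rangle$ is a positive trace. If $A\le B$, then $\operatorname{Tr}e^{-tB}\le\operatorname{Tr}e^{-tA}$, as one sees by differentiating along the segment from $A$ to $B$. Finally, $\operatorname{Tr}e^{-tL_\mu}=m\,p_t(e)$, while $\operatorname{Tr}e^{-tL'}$ lies between $p_t^\nu(e)$ and $m\,p_t^\nu(e)$. Hence $p_t(e)\simeq p^\nu_t(e)$, and Theorem \ref{th-main} applies.
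\end{proof}

\section{Groups of class two}\label{sec-two}

\subsection{The trace norm formula}

Let $s=2$. The functions $\vartheta_\xi$ and $\omega(\xi)$ depend only on $\beta=\xi|_{B_2}$, and we write $\vartheta$ and $\omega(\beta)$. We use the following description of the trace norm. If $A_{gh}=\langle a_g,b_h\rangle$, then $\|A\|_1\le(\sum|a_g|^2)^{1/2}(\sum|b_h|^2)^{1/2}$. If $A$ is real, there are real vectors with $A_{gh}=\langle a_g,b_h\rangle$ and $\sum|a_g|^2=\sum|b_h|^2=\|A\|_1$.

\begin{pro}\label{pro-two}
We have $\sigma_2(\beta)\asymp\psi_2(\beta)+\omega(\beta)$, with absolute constants.
\end{pro}

\begin{proof}
(1) \emph{Lower bound.} By (\ref{psik}), it suffices to show that $\omega\le C\sigma_2$. Let $\langle\pi(\cdot)v,v\rangle$ attain $\sigma_2(\beta)$, with $v$ cyclic. Put $U_g=\pi(0,g)$ and $V_h=\pi(\log h,e)$. Then
$$U_gV_h=e^{i\vartheta(g,h)}V_hU_g.$$
Let $\eps_g^2=\|U_gv-v\|^2+\|V_gv-v\|^2$ and $E_0=\{g:\eps_g\le1/4\}$. Since $\sum\mu(g)\eps_g^2=2\sigma_2$, we have $\mu(G\setminus E_0)\le32\sigma_2$.

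Let $P$ be the projection onto $v^\perp$, and put $\alpha_g=\langle U_gv,v\rangle$ and $\alpha'_h=\langle V_hv,v\rangle$. Then
\begin{align*}
\langle U_gV_hv,v\rangle&=\alpha_g\alpha'_h+\langle PV_hv,PU_g^*v\rangle,\\
\langle V_hU_gv,v\rangle&=\alpha_g\alpha'_h+\langle PU_gv,PV_h^*v\rangle .
\end{align*}
For $g,h\in E_0$, both $|\alpha_g|$ and $|\alpha'_h|$ exceed $1/2$. Dividing by $\alpha_g\alpha'_h$, we get
$$e^{i\vartheta(g,h)}=\frac{1+\langle y_h,x'_g\rangle}{1+\langle x_g,y'_h\rangle},\qquad |x_g|,|x'_g|\le2\eps_g,\quad|y_h|,|y'_h|\le2\eps_h .$$
Both inner products have modulus at most $1/4$. So $i\vartheta(g,h)$ is the difference of the principal logarithms of the numerator and the denominator. For $|x|,|y|\le1/2$,
$$\log(1+\langle x,y\rangle)=\Big\langle\bigoplus_{n\ge1}\frac{(-1)^{n-1}}n\,x^{\otimes n},\ \bigoplus_{n\ge1}y^{\otimes n}\Big\rangle,$$
and the two vectors on the right have norms at most $2|x|$ and $2|y|$. Hence, for every finite $E\subset E_0$, the trace norm in (\ref{omega}) is at most $C\sum\mu(g)\eps_g^2=2C\sigma_2$. Let $E$ increase to $E_0$.

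(2) \emph{Upper bound.} Let $\xi$ extend $\beta$. Let $E$ be a finite subset of the support of $\mu$, and let $\tau$ be the corresponding trace norm in (\ref{omega}). On $E\times E$, write $\vartheta(g,h)=\langle a_g,b_h\rangle$ with real vectors such that
$$\sum_{g\in E}\mu(g)|a_g|^2=\sum_{h\in E}\mu(h)|b_h|^2=\tau .$$
For $n\in\Z^E$, put $a(n)=\sum n_ga_g$ and $Q(n)=|a(n)|^2+\eps|n|^2$, where $\eps>0$. Choose $n$ at random with law $\rho(n)$ proportional to $e^{-Q(n)/2}$. Let $f\ge0$ be such that $f^2$ is the law of $x=\prod g^{n_g}$ in the abelian group $G/G_2$. We apply (\ref{schr}) to $f$.

Let $g\in E$, and let $e_g$ be the corresponding basis vector of $\Z^E$. The Cauchy--Schwarz inequality, Jensen's inequality and the symmetry of $\rho$ give
$$\langle f(\cdot\,g),f\rangle\ge\sum_n\sqrt{\rho(n)\rho(n+e_g)}=\Ee\,e^{-(Q(n+e_g)-Q(n))/4}\ge e^{-Q(e_g)/4}.$$
Therefore $\cE_\mu(f,f)\le\mu(G\setminus E)+(\tau+\eps)/4$.

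By Poisson summation, a Gaussian sum over a shifted lattice is at most the sum over the lattice itself \cite{Ban}. Completing the square, this gives $\Ee\,e^{\langle a(n),b\rangle}\le e^{|b|^2/2}$ for every $b$, and hence $\Ee\langle a(n),b\rangle^2\le|b|^2$. For $h\in E$, bilinearity of the bracket gives
$$\xi(\Ad(x)\log h)=\xi(\log h)\,e^{i\langle a(n),b_h\rangle}.$$
It follows that $\Ee\,\psi(\xi\circ\Ad x)\le2\psi(\xi)+\tau+2\mu(G\setminus E)$. Let $\eps\to0$ and optimize over $\xi$ and $E$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th-two}]
Identify $\widehat B_1$ with $B_2^\perp$. On this group, $\sigma_1=\psi$. Given $\beta$, choose an extension $\xi_0$ with $\psi(\xi_0)=\psi_2(\beta)$. Every extension is $\xi_0\eta$ with $\eta\in\widehat B_1$. Since $\sqrt\psi$ is subadditive and $\xi_0$ is a minimizer,
$$\psi(\xi_0\eta)\asymp\psi_2(\beta)+\psi(\eta).$$
By Proposition \ref{pro-two}, $\psi(\xi_0\eta)+\omega(\beta)\asymp\sigma_1(\eta)+\sigma_2(\beta)$. Integrate over $\eta$ and $\beta$, and apply Theorem \ref{th-J}.
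\end{proof}

\subsection{Examples on the Heisenberg group}\label{sec-exa}

Let $a,b$ be the standard generators of the discrete Heisenberg group. Write the values of $\xi$ at $\log a$, $\log b$ and $\log[a,b]$ as $e^{2\pi i\xi_1}$, $e^{2\pi i\xi_2}$ and $e^{2\pi i\theta}$. Under Haar measure, $\xi_1,\xi_2,\theta$ are independent and uniform on $[-1/2,1/2]$. We have $\vartheta(a^m,b^n)\equiv2\pi mn\theta$ modulo $2\pi$.

\begin{exa}[Power laws]
Let $\mu$ be carried by the powers of $a$ and $b$, with
$$\mu(a^n)\asymp(1+|n|)^{-1-\alpha_1},\qquad\mu(b^n)\asymp(1+|n|)^{-1-\alpha_2},\qquad\alpha_i\in(0,2).$$
Then $\psi\asymp|\xi_1|^{\alpha_1}+|\xi_2|^{\alpha_2}$. Put $w=1/\alpha_1+1/\alpha_2$ and, for small $\theta$, define $r$ by $r^w|\theta|=1/4$. Let $E$ consist of the $a^m$ with $|m|\le r^{1/\alpha_1}$ and the $b^n$ with $|n|\le r^{1/\alpha_2}$.

On $E$ there is no reduction modulo $2\pi$, so the matrix in (\ref{omega}) has two blocks of rank one. Both terms in (\ref{omega}) are of order $1/r$. Conversely, a set that omits a mass much smaller than $1/r$ contains most of the two top dyadic blocks of $E$, and these already contribute order $1/r$ to the trace norm. For $\theta$ away from $0$, $\omega\asymp1$. Hence $\omega\asymp|\theta|^{1/w}$, and $p_t(e)\asymp t^{-2w}$ for large $t$, in agreement with \cite{SCZ,CKSWZ}.
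\end{exa}

\begin{exa}[Lacunary jumps]
Let $\alpha>1$ and $n_k=2^{4^k}$. Let $\mu$ give mass $ck^{-\alpha}$ to each of $a^{\pm n_k}$ and $b^{\pm n_k^2}$, $k\ge1$. We show that, for large $t$,
$$-\log p_t(e)\asymp t^{\frac2{\alpha+1}}(\log t)^{\frac{\alpha-1}{\alpha+1}}.$$
Choose an integer $R$ with $R^{1+\alpha}\asymp t/\log t$. Then $R^2\log R$ and $tR^{1-\alpha}$ both have the stated order.

By the pigeonhole principle, there is a set of $\xi$ of measure at least $e^{-CR^2\log t}$ on which all the numbers $n_k\xi_1$, $n_l^2\xi_2$ and $n_kn_l^2\theta$, with $k,l\le R$, are within $t^{-3}$ of integers. On this set, $\psi+\omega\le CR^{1-\alpha}$. This gives the lower bound on $p_t(e)$.

For the upper bound, suppose that $\omega(\xi)<\delta R^{1-\alpha}$, where $\delta$ is a small constant. Then there are sets $A,A'\subset(R,2R]$ of $n=\lceil R/2\rceil$ integers such that the matrix
$$\Theta=\big(\vartheta(a^{n_k},b^{n_l^2})\big)_{k\in A,\,l\in A'}$$
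satisfies $\|\Theta\|_1\le CR$. The exponents $4^k+2\cdot4^l$ are distinct multiples of $4^R$. So the first $4^R$ binary digits of the fractional parts of the numbers $n_kn_l^2\theta$ are independent and uniform. Hence $\Theta$ can be coupled, with error at most $2\pi2^{-4^R}$ in each entry, to a matrix with independent uniform entries in $[-\pi,\pi]$.

The unit ball of the trace norm on real $n\times n$ matrices has volume at most $(Cn^{-3/2})^{n^2}$ \cite{SR}. Summing over $A$ and $A'$, the set $\{\omega<\delta R^{1-\alpha}\}$ has measure at most $4^R(CR^{-1/2})^{n^2}\le e^{-cR^2\log R}$. Theorem \ref{th-two} gives
$$p_t(e)\le e^{-cR^2\log R}+e^{-ctR^{1-\alpha}},$$
as required.
\end{exa}

\section{A geometry for measures with a finite moment}\label{sec-geom}

Let $G$ be finitely generated of polynomial growth, with word length $|\cdot|$. Let $\mu$ be symmetric with generating support. A \emph{length function} is a symmetric subadditive map $\ell:G\to[0,\infty)$ with $\ell(e)=0$. The following definition is modeled on extremal length in networks \cite{Duf}.

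\begin{defin}
Call a length function \emph{admissible} if $\sum_g\mu(g)\ell(g)^2\le1$. Set
$$\|x\|_\mu=\sup\{\ell(x):\ell\text{ admissible}\},\qquad V_\mu(r)=\#\{x:\|x\|_\mu\le r\}.$$
\end{defin}

\begin{theo}\label{th-geom}
Assume that $\sum_g|g|^\eps\mu(g)<\infty$ for some $\eps>0$. There are $c,C>0$ such that, for $t\ge2$,
$$\frac1{2V_\mu\big(Ct^{1/2}(\log t)^{3/2}\big)}\le p_t(e)\le\frac2{V_\mu\big(ct^{1/2}(\log t)^{-1/2}\big)}.$$
In particular, $-\log p_t(e)/\log t$ and $\log V_\mu(r)/(2\log r)$ have the same upper limit and the same lower limit at infinity.
\end{theo}

\begin{proof}
We may take $\eps\le1$, so that $\Ee|X_t|^\eps\le Ct$. Together with polynomial growth, this has two consequences for $t\ge2$. The entropy $H(t)$ of $p_t$ is at most $C\log t$, and there is a set $F_t$ with $\#F_t\le t^C$ and $p_t(F_t)\ge19/20$. Also, $p_t(e)=\max p_t$, so $-\log p_t(e)\le H(t)$.

(1) \emph{Upper bound.} The function
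$$\ell(x)=(p_t(e)-p_t(x))^{1/2}=2^{-1/2}\|p_{t/2}(\cdot\,x)-p_{t/2}\|_2$$
is a length function, and $\sum\mu(g)\ell(g)^2=-\partial_tp_t(e)$. Since $\log p_t(e)$ is convex in $t$ and vanishes at $0$, this sum is at most $p_t(e)H(t)/t$. Therefore
$$p_t(e)-p_t(x)\le C\,\|x\|_\mu^2\,\frac{\log t}t\,p_t(e).$$
So $p_t(x)\ge p_t(e)/2$ whenever $\|x\|_\mu\le c(t/\log t)^{1/2}$. Sum over these $x$.

(2) \emph{Lower bound.} Let $\ell$ be admissible, let $U\ge2$, and put $a=1/(10\sqrt U)$. Let $\mu'$ be the restriction of $\mu$ to $\{\ell\le1/a\}$. The omitted jumps have total rate at most $a^2$. So the walk driven by $\mu'$ agrees with $X$ up to time $U$ with probability at least $99/100$.

We bound its law $p'_U$ by Davies' method \cite{Dav}. The real part of the operator $e^{a\ell}L_{\mu'}e^{-a\ell}$ is at least
$$-\sum_g\mu'(g)(\cosh a\ell(g)-1)\ge-a^2 .$$
(Replace $\ell$ by $\min\{\ell,n\}$ and let $n\to\infty$ to justify the conjugation.) Hence $p'_U(x)\le e^{1-a\ell(x)}$. Summing over $F_U$, we obtain, with $C$ independent of $\ell$,
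\begin{equation}\label{tail}
\Pp\big(\ell(X_U)>C\sqrt U\log U\big)\le1/5 .
\end{equation}

Now let $T=nt$ with $n=\lceil C'\log t\rceil$. The increments $H((j+1)t)-H(jt)$ are non-increasing in $j$ \cite{KV}. So, for $C'$ large,
$$H(T+t)-H(T)\le H(T)/n\le1/4.$$
The left side is the mean, over $x$ with law $p_t$, of the relative entropy of the law of $xX_T$ with respect to $p_{T+t}$. By the inequalities of Markov and Pinsker, there is a set $A$ with $p_t(A)\ge1/2$ on which these two laws are within $1/2$ in total variation.

Let $x\in A$, let $\ell$ be admissible, and let $R=C\sqrt{2T}\log(2T)$, with $C$ as in (\ref{tail}). Then
$$\Pp(\ell(X_T)\le R)\ge4/5,\qquad\Pp(\ell(xX_T)\le R)\ge4/5-1/2.$$
These two events must intersect, so $\ell(x)\le2R$. As $A$ does not depend on $\ell$, we get $\|x\|_\mu\le2R$ on $A$. Thus $1/2\le p_t(A)\le p_t(e)V_\mu(2R)$, and $R\asymp t^{1/2}(\log t)^{3/2}$.
\end{proof}

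\end{document}
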